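\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{pl}[thm]{Presentation Lemma}
\theoremstyle{definition}
\newtheorem{sketch}[thm]{Outline of the argument}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}

\title{\large\bfseries GLOBAL FAMILIES OF TRIVIALISATIONS OF TORSORS\\ ON SMOOTH ALGEBRAS OVER PR\"UFER RINGS}
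\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Grothendieck--Serre conjecture and its analogue over valuation rings ask for a generically trivial reductive torsor to be trivial near any finite set of points. We prove a version that treats all points simultaneously. Let $X$ be a smooth affine scheme over a valuation ring of any rank or over a Dedekind domain, and let $G$ be any reductive $X$-group scheme. We show that every rational section of a $G$-torsor belongs to a single family of rational sections, parametrised by an affine space, which has a regular member near each point of $X$. Consequently, the torsor is trivial over every local-global ring over $X$. This removes the rank and isotropy hypotheses from a theorem of Kundu, and extends both that theorem and Liu's unramified Grothendieck--Serre theorem to rings with infinitely many maximal ideals.
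\end{abstract}

\tableofcontents

\section{The Grothendieck--Serre property at infinitely many points.}

According to the Grothendieck--Serre conjecture, a torsor under a reductive group over a regular semilocal domain has a section as soon as it has a rational one. Fedorov--Panin \cite{FP} and Panin \cite{Pa} proved this for rings containing a field. For unramified rings of mixed characteristic, \v{C}esnavi\v{c}ius--Fedorov \cite{CF} treated totally isotropic groups, and Liu \cite{Liu} recently treated all groups. The following non-noetherian counterpart is due to \v{C}esnavi\v{c}ius.

\begin{conj}[{\cite[Conjecture 1.1]{Ku}}]\label{conj}
Let $A$ be a domain obtained by semilocalising a smooth algebra over a valuation ring. Every generically trivial torsor under a reductive $A$-group scheme is trivial.
\end{conj}

Guo and Liu proved Conjecture~\ref{conj} for groups defined over the base \cite{GL2}, and for quasi-split groups when the base is one-dimensional \cite{GL1}. Kundu \cite[Theorem 1.3]{Ku} proved it for totally isotropic groups, again over a one-dimensional Pr\"ufer base.

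All of these results concern finitely many points of a smooth scheme. The trivialisation they produce depends on the chosen points, and they do not relate the trivialisations attached to different choices. Our main theorem places enough trivialisations for all points in one algebraic family. It applies, in particular, over every valuation ring and every Dedekind domain.

\begin{thm}\label{thm:main}
Let $R$ be a Pr\"ufer domain that is semilocal or has noetherian spectrum, and let $B$ be a smooth $R$-algebra that is a domain. Let $G$ be a reductive $B$-group scheme, $E$ a $G$-torsor over $B$, and $\sigma\in E(B[1/f])$ a section, where $0\neq f\in B$. There exist
\[
F\in B[T_1,\ldots,T_n]\qquad\text{and}\qquad \Phi\in E\bigl(B[T_1,\ldots,T_n][1/F]\bigr)
\]
such that
\begin{enumerate}[\upshape(i)]
\item $F(0)$ is a positive power of $f$, and $\Phi(0)=\sigma$;
\item for every prime $\mathfrak p\subset B$, the polynomial $F$ takes a nonzero value on $\kappa(\mathfrak p)^n$.
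\end{enumerate}
In particular, $E$ is trivial over every local-global $B$-algebra.
\end{thm}

Recall that a ring is \emph{local-global} if every polynomial in several variables that takes a nonzero value over each of its residue fields takes a unit value over the ring itself \cite{EG}. Semilocal rings are local-global. So are the rings that are zero-dimensional modulo their Jacobson radical, the ring of all algebraic integers, and the Nagata ring $B(t)$ of any ring $B$. The latter is the localisation of $B[t]$ at the polynomials whose coefficients generate $B$, and it has as many maximal ideals as $B$. Reductive groups over local-global rings were studied by Gille and Neher \cite{GN}.

\begin{cor}\label{cor}
Let $R$ be as in Theorem~\ref{thm:main}. Let $A$ be a local-global domain that is a filtered colimit of smooth $R$-algebras, let $K$ be its fraction field, and let $G$ be a reductive $A$-group scheme.
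\begin{enumerate}[\upshape(a)]
\item The map $H^1(A,G)\to H^1(K,G)$ is injective.
\item For $0\neq f\in A$, every element of $G(A[1/f])$ is $\mathrm R$-equivalent over $A[1/f]$ to an element of $G(A)$.
\end{enumerate}
\end{cor}

Here $\mathrm R$-equivalence is meant in the sense of \cite{GS}: the two elements are joined by a morphism to $G$ from an open neighbourhood of the sections $0$ and $1$ in $\A^1_{A[1/f]}$. By Popescu's theorem \cite[Tag 07GC]{SP}, the corollary applies to all noetherian local-global domains that are flat and geometrically regular over a Dedekind domain.

After semilocalising the base, Theorem~\ref{thm:main} contains the following statement, and hence both Conjecture~\ref{conj} and Kundu's theorem. We prove this special case first.

\begin{thm}\label{thm:semilocal}
Let $B$ be a domain that is smooth over an arbitrary Pr\"ufer domain, and let $G$ be a reductive $B$-group scheme. A generically trivial $G$-torsor over $B$ is trivial over every semilocalisation of $B$.
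\end{thm}

\begin{rem}
We do not know whether the assumption on $R$ in Theorem~\ref{thm:main} can be dropped. It is used only to make an induction terminate. We also prove no ramified case of the Grothendieck--Serre conjecture. However, Theorem~\ref{thm:global} shows that this conjecture implies Theorem~\ref{thm:main} for every regular domain $B$.
\end{rem}

\begin{sketch}\leavevmode
\begin{enumerate}[(1)]
\item Following \cite{CF}, we use a relative curve to join $E$ to the trivial torsor by a family defined on an open of the projective line. We then arrange that the whole family is trivial away from a divisor that does not depend on the parameter (Proposition~\ref{prop:family}). For this we modify torsors along a finite \'etale divisor, as in \cite{FP}.
\item On a second relative curve, we substitute a polynomial for the parameter and extend the result to $\PP^1$ by dilation. This graph construction is due to Liu \cite[\S3]{Liu}. In our setting the graph has to lie in the domain of the family only along the fixed divisor. So we need no closed subset of codimension two to be finite over the base of the curve. That finiteness is the source of the rank restriction in \cite{Ku}. This proves Theorem~\ref{thm:semilocal}.
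\item To globalise, we glue $E$ to the trivial torsor on the smooth $B$-scheme $u(1-uw)=f$, and apply Theorem~\ref{thm:semilocal} along two sections of this scheme. This deforms $\sigma$ to a section that is regular at a prescribed point, without losing any of the domain of $\sigma$ (Proposition~\ref{prop:step}). The operation can be applied to a whole family of sections, and noetherian induction gives Theorem~\ref{thm:main}.
\end{enumerate}
\end{sketch}

\subsection*{Notations and conventions}
\begin{itemize}
\item[$\circ$] Reductive group schemes have connected fibres, and torsors are right torsors.
\item[$\circ$] We write $V(f)$ and $D(f)$ for the vanishing locus of $f$ and its complement, $\kappa(x)$ for a residue field, and $\Jac(A)$ for the Jacobson radical.
\item[$\circ$] If a closed subset of $\Spec A$ misses $V(I)$, then it lies in $V(h)$ for some $h\in 1+I$. We use this to shrink affine schemes around closed subschemes.
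\end{itemize}

\section{A presentation lemma and torsors over the projective line.}

We begin with the known results that we use.

\begin{prop}\label{known:prufer}
Let $R$ be a semilocal Pr\"ufer domain of finite Krull dimension and $X$ a smooth $R$-scheme.
\begin{enumerate}[\upshape(a)]
\item The local ring of $X$ at a generic point of its fibre over $\mathfrak p\subset R$ is a valuation ring with the same value group as $R_{\mathfrak p}$ \cite[th\'eor\`eme A]{MB}.
\item Generically trivial torsors under reductive $R$-group schemes are trivial \cite[Appendix A]{GL2}, \cite[Proposition 3.2]{Ku}.
\item If $X$ is a relative curve, $G$ is a reductive $X$-group scheme and $z$ is a closed point of a non-generic fibre, then every $G$-torsor over $\Spec(\cO_{X,z})\setminus\{z\}$ extends to $\cO_{X,z}$ \cite{GL1}, \cite[Proposition 3.4]{Ku}.
\end{enumerate}
\end{prop}

\begin{prop}\label{known:P1}
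Let $G$ be a reductive group scheme over a semilocal ring $A$, and let $\sF$ be a $G$-torsor over $\PP^1_A$.
\begin{enumerate}[\upshape(a)]
\item If $\sF$ is trivial on the closed fibres, then it is pulled back from $A$ \cite[Proposition 3.1]{CF}.
\item The pullbacks of $\sF$ along any two sections of $\PP^1_A$ are isomorphic \cite[\S3]{CF}, \cite[Proposition 3.8]{Ku}.
\item If $A$ is a field and $\sF$ is trivial at $\infty$, then $\sF\cong\mu_*\cO(1)$ for a cocharacter $\mu\colon\Gm\to G$ \cite{Gi,An}.
\end{enumerate}
\end{prop}

We also use \emph{excision}, a form of Nisnevich descent. Let $e\colon C\to C_0$ be \'etale and an isomorphism over a finitely presented closed subscheme $Y\subset C_0$. Then $e^*$ is an equivalence from torsors on $C_0$ trivialised away from $Y$ to torsors on $C$ trivialised away from $e^{-1}(Y)$.

The next lemma is a localised form of \cite[Lemma 3.3]{Liu}, with the same proof. The idea goes back to Quillen \cite{Qu}.

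\begin{lem}\label{lem:dilation}
Let $S$ be a ring, $b\in S$ a nonzerodivisor, $G$ a reductive $S$-group scheme and $\delta\in 1+xS[1/b][x]$. Put $S'=S[1/b][x,1/\delta]$. For $j\gg0$, put $S_j=S[x/b^j,1/\delta]\subset S'$.
\begin{enumerate}[\upshape(a)]
\item A $G$-torsor over $S'$ that is trivial along $x=0$ extends to $S_j$ for $j\gg0$.
\item An element $h\in G(S')$ with $h(0)=1$ lies in $G(S_j)$ for $j\gg0$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\delta(0)=1$, evaluation at $x=0$ gives
\[
S'\times_{S[1/b]}S=\bigl(S+xS[1/b][x]\bigr)[1/\delta]=\textstyle\bigcup_j S_j .
\]
In (a), Milnor patching \cite[Proposition 3.1]{Liu} glues the given torsor and the trivial torsor over $S$ to a torsor over this ring. In (b), the pair $(h,1)$ is a point of the affine scheme $G$ with values in this ring. Both descend to some $S_j$ because $G$ is finitely presented.
\end{proof}

Our geometric input is a variant of the quasi-finite re-embedding lemmas of \cite[\S2]{CF}. It concerns only a neighbourhood of one section, and for that reason it holds over any base.

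\begin{pl}\label{pl}
Suppose given
\begin{itemize}
\item[$\circ$] a smooth affine scheme $X$ of pure relative dimension $d\geqslant1$ over a ring $R$,
\item[$\circ$] finitely many points $x_i\in X$, with semilocal ring $A$,
\item[$\circ$] a function $f$ on $X$ that is nonzero in the local ring of the $R$-fibre at each $x_i$, and
\item[$\circ$] a reductive $X$-group scheme $G$.
\end{itemize}
Then there exist
\begin{enumerate}[\upshape(i)]
\item a smooth affine $A$-curve $C$, a section $s\in C(A)$, an $R$-morphism $q\colon C\to X$ such that $q\circ s$ is the canonical map, and an isomorphism $q^*G\cong (G_A)_C$ that is the identity along $s$;
\item an $A$-finite closed subscheme $Y\subset\Spec A[t]$ and a monic $Q\in 1+tA[t]$ such that every closed point of $Y$ lies in $V(tQ)$;
\item an \'etale $A$-morphism $e\colon C\to D(Q)$ with $e\circ s=0$, such that $e^{-1}(Y)=V(q^*f)$ and $e$ maps this subscheme isomorphically onto $Y\cap D(Q)$.
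\end{enumerate}
\end{pl}

\begin{proof}
\emph{The curve.} Let $s$ be the diagonal section of $X\times_R\Spec A$. Its conormal module is free, so we may lift a basis to functions $z_1,\ldots,z_d$ that vanish on $s$. At each closed point of $s$, the restriction of $f$ to the fibre over $\Spec A$ expands as a nonzero power series in the $z_j$. Order monomials lexicographically, with the exponent of $z_d$ most significant. For weights $1\ll n_2\ll\cdots\ll n_d$, the least monomial of each of these finitely many series is its unique monomial of least weight. Hence none of the series is killed by the substitution $z_j=z_1^{n_j}$ for $j\geqslant 2$.

Let $C$ be cut out by the $z_j-z_1^{n_j}$, let $q$ be the projection to $X$, and put $z=z_1$. Then $z\colon C\to\A^1_A$ is \'etale along $s$. Moreover, $V(q^*f)$ is quasi-finite over $A$ at its points on $s$, by openness of the quasi-finite locus.

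\emph{The group.} The $C$-scheme of isomorphisms $q^*G\cong(G_A)_C$ is smooth. It is affine over the separated \'etale $C$-scheme of outer isomorphisms \cite[expos\'e XXIV, \S1]{SGA}, so each finite set of its points lies in an affine open. Since $A$ is semilocal, the identity section over $s$ lies in an affine open. Cut this open by functions that vanish on the identity section and give a basis of the differentials relative to $C$ along it. The result is \'etale over $C$ along that section, and we take it as our new $C$. After shrinking around $s$, we have (i), the equality $V(z)=s$, and quasi-finiteness of $Y_C:=V(q^*f)$ over $A$.

\emph{The embedding.} By Zariski's main theorem, $Y_C$ is open in a finite $A$-scheme $Y'$. The scheme $S=Y_C\cap s$ is finite over $A$, hence closed in $Y'$. Let $I$ be its ideal. As $Y'$ is semilocal, there is a $y\in I$ that is congruent to $z$ modulo $I^2$ and is a unit at the closed points outside $S$. Then $I=(y)$.

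Let $Y\subset\A^1_A$ be the schematic image of the finite morphism $y\colon Y'\to\A^1_A$. The cokernel of $A[t]\to\cO(Y')$ is a finite module. It vanishes modulo $t$ because $A\to\cO(S)$ is onto. It is therefore killed by some $Q\in1+tA[t]$, so that $Y'\to Y$ is an isomorphism over $D(Q)$.

On $Y_C$ we have $y=z+z^2c$ for some function $c$. By lifting $c$ we extend $y|_{Y_C}$ to a function $e$ on $C$ that vanishes on $s$ and is \'etale along $s$. Consider the points of $Y'$ that lie outside $Y_C$ or at which $e$ is not \'etale, together with the closed points outside $S$. They form a closed subset disjoint from $S$, and its image in $\A^1_A$ is closed and misses $t=0$. After multiplying $Q$ by an element of $1+tA[t]$, this image lies in $V(Q)$. Next add to $Q$ a monic multiple of $t$ of large degree that vanishes on $Y$. This makes $Q$ monic without changing $Q|_Y$, and gives (ii).

Replace $C$ by $e^{-1}(D(Q))$. Now $Y_C\cong Y\cap D(Q)$, and $e$ is \'etale along $s\cup Y_C$. Shrink $C$ around $s\cup Y_C$ so that $e$ is \'etale. Then $Y_C$ is a section of the separated \'etale morphism $e^{-1}(Y)\to Y\cap D(Q)$, so it is open and closed in $e^{-1}(Y)$. Its complement misses $s$, because $s\cap e^{-1}(Y)=S$. One more shrinking around $s\cup Y_C$ removes this complement and gives (iii).
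\end{proof}

The last lemma of this section lets us prescribe the poles of a trivialisation on the projective line. Its method is that of \cite{FP} and \cite[\S3]{CF}.

\begin{lem}\label{lem:poles}
Let $G$ be a reductive group scheme over a semilocal ring $O$, and let $\sF$ be a $G$-torsor over $\PP^1_O$ that is trivial at $\infty$. Let $P\in O[t]$ be monic of degree $r\geqslant1$, with $O'=O[t]/(P)$ \'etale over $O$ and $G_{O'}$ split. Then, for some $m\geqslant1$, the pullback of $\sF$ along $t\mapsto t^m$ is trivial over $\PP^1_O\setminus V(P)$.
\end{lem}

\begin{proof}
Fix a splitting of $G_{O'}$, with maximal torus $T$. On each connected component of $\Spec O'$, let $\Lambda$ be the quotient of $X_*(T)$ by the coroot lattice. Choose $N\geqslant1$ that kills the torsion of these finitely many groups. Put $m=Nr$, and let $\sF'$ be the pullback of $\sF$.

The completion of $O[t]$ along $P$ is $O'[[y]]$, where $y=P$. By Proposition~\ref{known:P1}(b) applied over $O'$, the torsor $\sF'$ is trivial over $V(P)$. By smoothness it has a section $\varepsilon$ over $O'[[y]]$.

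Let $k$ be the residue field of $O$ at a maximal ideal. Write $\sF_k\cong\mu_*\cO(1)$ by Proposition~\ref{known:P1}(c), so that $\sF'_k\cong(N\mu)_*\cO(r)$. Since $V(P)_k$ has degree $r$, the torsor $\sF'_k$ has a section $\rho$ away from $V(P)_k$ with the following property. At each point of $V(P)_k$, with residue field $k'$,
\[
\rho=\varepsilon\gamma\qquad\text{for some}\qquad \gamma\in G(k'[[y]])\cdot\mu(y)^N .
\]
The cocharacter $\mu_{k'}$ is $G(k')$-conjugate to some $\nu\in X_*(T)$. Let $\chi$ be a character of $G$ over the component of $\Spec O'$ in question. The integer $\langle\chi,\nu\rangle$ is the fibre degree of the line bundle $\chi_*\sF$, so it depends only on that component. Hence the same is true of the class of $\nu$ in $\Lambda$ modulo torsion, and of the class of $N\nu$ in $\Lambda$. Choose a cocharacter $\nu_0$ of $T$ over $O'$ that represents the latter class on every component.

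Let $G^+\subset G(k'((y)))$ be the subgroup generated by the root groups. It is normal with abelian quotient, and it contains $\alpha^\vee(y)$ for every coroot $\alpha^\vee$. The Bruhat decomposition of $G(k')$ and the big cell show that $G(k'[[y]])\subset G^+\cdot T(k'[[y]])$. Therefore
\[
\gamma\in g\cdot\nu_0(y)\cdot T(k'[[y]])\qquad\text{for some } g\in G^+.
\]
The map $O'((y))\to\prod k'((y))$ is onto, where the product runs over all closed points of $\Spec O'$. By lifting root elements, we find one $\tilde g\in G(O'((y)))$ that lifts all the elements $g$.

Glue $\sF'|_{\PP^1_O\setminus V(P)}$ to the trivial torsor over $O'[[y]]$ along the section $\varepsilon\,\tilde g\,\nu_0(y)$, using Beauville--Laszlo gluing \cite[Lemma 2.2.11]{BC}. On each closed fibre, $\rho$ extends to a global section of the glued torsor. By Proposition~\ref{known:P1}(a), this torsor is pulled back from $O$. It is trivial at $\infty$, hence trivial, and it agrees with $\sF'$ away from $V(P)$.
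\end{proof}

\section{The semilocal case for all groups and all ranks.}\label{sec:semilocal}

We first reduce the size of the base.

\begin{rem}\label{rem:approx}
A semilocal Pr\"ufer domain $R$ is the filtered union of the rings $R_0=R\cap K_0$, where $K_0$ runs over the finitely generated subfields of its fraction field. Each $R_0$ is an intersection of finitely many valuation rings of $K_0$, all of finite rank. So $R_0$ is a Pr\"ufer domain with finite spectrum. The data $(B,G,E,f,\sigma)$ of Theorem~\ref{thm:main} descend to a smooth algebra $B_0$ over some $R_0$. By flatness $B_0\subset B$, so $B_0$ is a domain.
\end{rem}

In Theorem~\ref{thm:semilocal}, write $X=\Spec B$, let $R$ be the base and $E$ the torsor, and let $A$ be the semilocal ring at the given points $x_i$. By semilocalising $R$ and using Remark~\ref{rem:approx}, we may assume that $\Spec R$ is finite. We may also replace $X$ by $\A^1_X$ and $x_i$ by $(x_i,0)$. We keep these assumptions throughout this section.

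Let $O$ be the semilocal ring of $X$ at the generic points of the fibre components through the $x_i$. It is a localisation of $A$. By Proposition~\ref{known:prufer}(a), it is a Pr\"ufer domain with finite spectrum. Its residue fields at maximal ideals are infinite, and the added coordinate is an element of $\Jac(A)\cap O^\times$.

\begin{prop}\label{prop:family}
There exist $\Delta\in1+\lambda(1-\lambda)A[\lambda]$, a $G$-torsor $\sE$ over $A[\lambda,1/\Delta]$, an element $f\in A\cap O^\times$ and a section $\tau$ of $\sE$ over $A[\lambda,1/(f\Delta)]$ such that
\begin{enumerate}[\upshape(i)]
\item $\sE|_{\lambda=0}\cong E_A$, and
\item $\tau|_{\lambda=1}$ extends to a section of $\sE|_{\lambda=1}$ over $A$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{known:prufer}(b), $E$ is trivial over $O$. It is therefore trivial over $B[1/f_0]$ for some $f_0\in B\cap O^\times$. Apply Presentation Lemma~\ref{pl} to $f_0$. By excision, $q^*E$ descends to a $G_A$-torsor over $D(Q)$ that is trivialised away from $Y$. Gluing it to the trivial torsor gives a torsor $\sF$ over
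\[
\mathcal V=D(Q)\cup(\PP^1_A\setminus Y).
\]
This open contains the sections $0$ and $\infty$, along which $\sF$ is $E_A$ and trivial, respectively.

The complement of $\mathcal V_O$ in $\PP^1_O$ is finite over $O$, so it is a finite set. We extend $\sF_O$ over its points one at a time, treating generisations first. At a point of the generic fibre this is possible because the local ring is a discrete valuation ring and $\sF$ is generically trivial. At the other points we use Proposition~\ref{known:prufer}(c). Each extension over a local ring spreads out, so $\sF_O$ extends to $\PP^1_O$.

Since $O$ is a normal semilocal domain, $G$ splits over a finite \'etale $O$-algebra $O'$ of some degree $r\geqslant 1$. This is \cite[expos\'e XXIV, 4.1.6]{SGA}, combined with noetherian approximation. The residue fields being infinite, we have $O'=O[\theta]$ for some $\theta$. Choose $a\in\Jac(A)\cap O^\times$ that multiplies every coefficient of the characteristic polynomial of $\theta$ into $\Jac(A)$. The characteristic polynomial $P$ of the generator $1+a\theta$ then satisfies
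\[
P\in A[t],\qquad P\equiv(t-1)^r \pmod{\Jac(A)}.
\]
Thus $V(P)$ is closed in $\PP^1_A$ and misses the sections $0$ and $\infty$ over the whole of $\Spec A$.

Take $m$ as in Lemma~\ref{lem:poles}, and let $\mathcal V'$ and $\sF'$ be the pullbacks of $\mathcal V$ and $\sF$ along $t\mapsto t^m$. The open $\mathcal V'\setminus V((t-1)P)$ contains $0$ and $\infty$, and $\sF'$ is trivial on its base change to $O$. In the coordinate $\lambda=t/(t-1)$, the two sections become $\lambda=0$ and $\lambda=1$. So this open contains $D(\Delta)$ for some $\Delta\in1+\lambda(1-\lambda)A[\lambda]$.

Let $\sE=\sF'|_{D(\Delta)}$. It has a section after base change to $O$, and hence a section $\tau$ after inverting a single $f\in A\cap O^\times$. Since $\sE|_{\lambda=1}$ is trivial, translating $\tau$ by an element of $G(A[1/f])$ gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semilocal}]
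Shrink $X$ around the $x_i$ so that the data of Proposition~\ref{prop:family} are defined over $X$. Apply Presentation Lemma~\ref{pl} to $f$. From now on $C$, $q$, $e$, $Y$ and $Q$ refer to this second application.

\emph{Descending the family.} Since $V(q^*f)\cong Y\cap D(Q)$, there is a polynomial
\[
\Delta_0=1+\lambda(1-\lambda)h(\lambda),\qquad h\in A[t,1/Q][\lambda],
\]
whose pullback to $V(q^*f)\times\A^1$ equals that of $\Delta$. The morphism
\[
\A^1_C\supset D(q^*\Delta\cdot e^*\Delta_0)\longrightarrow D(\Delta_0)\subset\A^1_{D(Q)}
\]
is \'etale and is an isomorphism over the preimage of $Y$. Its source contains the sections $\lambda=0$ and $\lambda=1$. By excision, $(q^*\sE,q^*\tau)$ descends to a $G_A$-torsor $\sE_0$ over $A[t,1/Q][\lambda,1/\Delta_0]$ that is trivialised away from the preimage of $Y$. By Proposition~\ref{prop:family}(ii) and excision, $\sE_0$ is trivial along $\lambda=1$. Its restriction to $t=\lambda=0$ is $E_A$.

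\emph{Passing to a graph.} Substitute $\lambda=1-Q^N$. For $N\gg0$, the image of $\Delta_0$ is
\[
\delta=1+(1-Q^N)\,Q^N h(1-Q^N)\ \in\ 1+tQ\,A[t].
\]
All closed points of $Y$ lie in $V(tQ)$, so $D(\delta)$ contains $Y$. It also contains $V(Q)$ and the section $t=0$.

Apply Lemma~\ref{lem:dilation}(a) with $S=A[t]$, $b=Q$ and $x=1-\lambda$. It extends $\sE_0$ to $A[t][x/Q^j,1/\Delta_0]$ for some $j$. Take $N\geqslant j$ and pull this extension back along $x/Q^j\mapsto Q^{N-j}$. We obtain a torsor $\sF$ over $A[t,1/\delta]$ whose restriction to $D(Q\delta)$ is the pullback of $\sE_0$ along $\lambda=1-Q^N$. Consequently $\sF|_{t=0}\cong E_A$, and $\sF$ is trivial away from $Y\cup V(Q)$.

\emph{Conclusion.} Since $Q$ is monic, $Y\cup V(Q)$ is finite over $A$. It is therefore closed in $\PP^1_A$, and it lies in $D(\delta)$. Gluing $\sF$ to the trivial torsor on its complement gives a torsor over $\PP^1_A$ that is $E_A$ at $0$ and trivial at $\infty$. By Proposition~\ref{known:P1}(b), $E_A$ is trivial.
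\end{proof}

\section{From finitely many points to all points.}

The argument of this section does not involve the base $R$. Let $B$ be any domain and $G$ a reductive $B$-group scheme. We consider the following condition.
\begin{itemize}
\item[$(*)$] For every smooth $B$-algebra $B'$ that is a domain, every generically trivial $G$-torsor over $B'$ is trivial over every semilocalisation of $B'$.
\end{itemize}
This condition passes to polynomial rings over $B$. By Theorem~\ref{thm:semilocal}, it holds whenever $B$ is smooth over a Pr\"ufer domain.

The key step is to apply $(*)$ to a torsor that records $\sigma$ as well as $E$. This torsor lives on an affine model of $\Spec B$ with the divisor $V(f)$ doubled, of the kind familiar from Danielewski's surfaces \cite{Da}. The final extension by dilation parallels Gromov's localisation of sprays \cite[\S3.5]{Gr}.

\begin{prop}\label{prop:step}
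Assume $(*)$ and put $X=\Spec B$. Let $E$ be a $G$-torsor over $X$, let $\sigma\in E(B[1/f])$ with $f\neq0$, and let $z\in X$. There exist an open $\Omega\subset\A^1_X$ and an $X$-morphism $\Psi\colon\Omega\to E$ such that
\begin{enumerate}[\upshape(i)]
\item $\Omega$ contains $D(f)\times\{0\}$, and $\Psi$ restricts to $\sigma$ there;
\item the fibre of $\Omega$ over $z$ has a $\kappa(z)$-rational point.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The doubled torsor.} Put
\[
M=\Spec B[u,w]/\bigl(u(1-uw)-f\bigr),\qquad v=1-uw .
\]
The partial derivatives $1-2uw$ and $-u^2$ generate the unit ideal, so $M$ is smooth over $X$. The coordinate $u$ identifies the open $D(u)\subset M$ with $\mathbb G_{m,X}$. The element $f$ is a nonzerodivisor on $M$, and $u$ is invertible where $f$ is. So $M$ is integral.

The opens $D(u)$ and $D(v)$ cover $M$, and their intersection is the preimage of $D(f)$. Let $\sE$ be the $G$-torsor over $M$ obtained by gluing $E|_{D(v)}$ to the trivial torsor on $D(u)$ by means of $\sigma$. It is generically trivial. Consider the two sections of $M\to X$ given by
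\[
s_0\colon (u,w)=(f,0),\qquad s_1\colon (u,w)=(1,1-f).
\]
The first lies in $D(v)$ and the second in $D(u)$.

By $(*)$, the torsor $\sE$ has a section over an open $N\subset M$ that contains $s_0(z)$ and $s_1(z)$. This section consists of
\[
\tau\in E(N\cap D(v))\quad\text{and}\quad\gamma\in G(N\cap D(u)),\qquad\text{with }\tau=\sigma\gamma\text{ on }N\cap D(uv).
\]
We regard $\gamma$ as a function of $u$ on an open of $\mathbb G_{m,X}$. Choose $b\in B$ with $z\in D(b)$ such that both sections map $D(b)$ into $N$. Then $\tau_0:=s_0^*\tau$ is a section of $E$ over $D(b)$. The function $\gamma$ is defined at $u=1$ over $D(b)$, and at $u=f$ over $D(bf)$. Moreover,
\begin{equation}\label{eq:tau}
\tau_0=\sigma\cdot\gamma(f)\qquad\text{over }D(bf).
\end{equation}

\emph{Recovering the whole domain of $\sigma$.} The function
\[
h(x)=\gamma(f)\,\gamma(f+x)^{-1}
\]
is defined on a neighbourhood of the zero section of $\A^1_{D(bf)}$, and $h(0)=1$. Such a neighbourhood contains $D(\delta)$ for some $\delta\in1+xB[1/(bf)][x]$. Apply Lemma~\ref{lem:dilation}(b) with $S=B[1/f]$. For some $j$, it shows that $h(b^jT)$ extends to an open $\Omega_0\subset\A^1_{D(f)}$ that contains the zero section over all of $D(f)$. Put
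\[
\Psi_0(T)=\sigma\cdot h(b^jT)\qquad\text{on }\Omega_0 .
\]
Then $\Psi_0(0)=\sigma$.

Let $\Omega_1\subset\A^1_{D(b)}$ be the open on which $f+b^jT$ lies in $N\cap D(u)$. It contains the section $T=(1-f)/b^j$ over $D(b)$. Put
\[
\Psi_1(T)=\tau_0\cdot\gamma(f+b^jT)^{-1}\qquad\text{on }\Omega_1 .
\]
By \eqref{eq:tau}, the morphisms $\Psi_0$ and $\Psi_1$ agree at the generic point. Since $\A^1_X$ is integral and $E$ is separated, they glue to a morphism $\Psi$ on $\Omega=\Omega_0\cup\Omega_1$. It satisfies (i) and (ii).
\end{proof}

\begin{thm}\label{thm:global}
Let $B$ be a domain with noetherian spectrum, and let $G$ be a reductive $B$-group scheme that satisfies $(*)$. For every $G$-torsor $E$ over $B$ and every $\sigma\in E(B[1/f])$ with $f\neq0$, there exist $F$ and $\Phi$ that satisfy {\upshape(i)} and {\upshape(ii)} of Theorem~\ref{thm:main}.
\end{thm}

\begin{proof}
Consider all pairs $(F,\Phi)$, in any number $n\geqslant0$ of variables, that satisfy (i). The pair $(f,\sigma)$ is one of them. To such a pair attach
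\[
W(F)=\{x\in\Spec B : F\text{ takes a nonzero value on }\kappa(x)^n\}.
\]
This set is open, because a point of $\kappa(x)^n$ lifts to a section of affine space near $x$. Since $\Spec B$ is noetherian, we may choose a pair for which $W(F)$ is maximal.

Suppose that $z\notin W(F)$. Apply Proposition~\ref{prop:step} to the ring $B[T_1,\ldots,T_n]$, the section $\Phi$ over $D(F)$, and the point $(z,0)$. We obtain an open $\Omega\subset\A^{n+1}_B$ and a morphism $\Psi\colon\Omega\to E$ that extends $\Phi$ on $D(F)\times\{0\}$. The fibre of $\Omega$ over $z$ has a $\kappa(z)$-rational point $\omega$.

Let $J$ be the ideal of the complement of $\Omega$. Because $\Omega$ contains $D(F)\times\{0\}$, there is an $F_1\in J$ with $F_1|_{T_{n+1}=0}=F^l$ for some $l\geqslant1$. There is also an $F_2\in J$ with $F_2(\omega)\neq0$. Set
\[
F'=F_1+T_{n+2}F_2 .
\]
Then $D(F')\subset\Omega\times\A^1$, so $\Psi$ pulls back to a section $\Phi'$ of $E$ over $D(F')$. The pair $(F',\Phi')$ satisfies (i). Setting $T_{n+1}=T_{n+2}=0$ shows that $W(F')\supset W(F)$. Finally, $F'$ is nonzero at $(\omega,0)$ or at $(\omega,1)$, so $z\in W(F')$. This contradicts maximality. Hence $W(F)=\Spec B$, which is (ii).
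\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Properties (i) and (ii) are preserved by base change. By Remark~\ref{rem:approx}, we may therefore assume that $R$ has noetherian spectrum. The finitely generated $R$-algebra $B$ then has noetherian spectrum as well \cite{OP}. Theorem~\ref{thm:semilocal} gives $(*)$, and Theorem~\ref{thm:global} gives $F$ and $\Phi$.

Let $A$ be a local-global $B$-algebra. By (ii), $F$ takes a nonzero value over every residue field of $A$. So $F(a)\in A^\times$ for some $a\in A^n$, and $\Phi(a)\in E(A)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $E$ be a $G$-torsor over $A$ with a section $\sigma$ over $A[1/f]$, where $f\neq0$. These data descend to a smooth $R$-algebra $B$. Such an algebra is a finite product of domains, and $B\to A$ factors through one of them. Theorem~\ref{thm:main} therefore provides $F$ and $\Phi$ over $A$, and an $a\in A^n$ with $F(a)\in A^\times$. In particular, $E$ is trivial.

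For (a), let $E_1$ and $E_2$ be generically isomorphic $G$-torsors. Apply the above to $\operatorname{Isom}_G(E_1,E_2)$, which is a generically trivial torsor under the reductive group $\operatorname{Aut}_G(E_1)$.

For (b), take $E=G$ and let $\sigma$ be the given element. The polynomial $F(\lambda a)$ takes unit values in $A[1/f]$ at $\lambda=0$ and $\lambda=1$. Hence $\lambda\mapsto\Phi(\lambda a)$ joins $\sigma$ to $\Phi(a)\in G(A)$.
\end{proof}

\begin{rem}
Over a non-noetherian base, the smoothness hypothesis of Corollary~\ref{cor} cannot be weakened to flatness with geometrically regular fibres. Let $R=\bigcup_n\mathbb R[[\pi^{1/n}]]$, let $\mathfrak n$ be the maximal ideal of $R\otimes_{\mathbb R}\mathbb C$, and let $A=\mathbb R+\mathfrak n$. This is a flat local $R$-algebra. Its special fibre is $\mathbb R$, because the maximal ideal of $R$ is idempotent. Its generic fibre is the field $\operatorname{Frac}(R)(\sqrt{-1})$. The $\mathrm{SO}_2$-torsor $x^2+y^2=-1$ over $A$ is generically trivial, but it has no point over the residue field.
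\end{rem}

\end{document}
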